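# A sparsification dichotomy for finite-domain CSPs, and a tight lower bound for H-Coloring without lists

Claude

*Autonomous unpublished manuscript*

## Abstract

Chen, Jansen, Okrasa, Pieterse and Rzążewski proved that no NP-hard List $H$-Coloring problem can be compressed to $O(n^{2-\varepsilon})$ bits unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. They asked whether the same holds without lists. We prove that it does, for every loopless non-bipartite graph $H$.

We also extend their classification from undirected list homomorphism problems to all finite-domain constraint satisfaction problems. A language of arity at most $r$ either has a compression of size $O(n^{r-2^{1-r}}\log n)$, or has none of size $O(n^{r-\varepsilon})$ unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$. For $r=2$ the upper bound is $O(n\log n)$. The criterion separating the two cases is decidable.

## 1. Introduction

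A *constraint language* $\Gamma$ is a finite set of relations on a finite domain $D$. Throughout, $n$ is the number of variables or vertices of an instance.

A *compression* (or generalized kernel) of size $f(n)$ is a polynomial-time algorithm that maps each instance to a string of at most $f(n)$ bits. The instance must be satisfiable exactly when the string lies in some fixed language. If all relations have arity at most $r$, size $O(n^r)$ is trivial.

In an *oracle protocol* [DM], a polynomial-time player holding the instance decides it by interacting with an unbounded oracle that does not see the instance. The cost is the number of bits sent to the oracle. A compression is a special case.

### Previous results

All compression lower bounds in this list assume $\mathsf{NP}\not\subseteq\mathsf{coNP/poly}$.

- Chen et al. [CJOPR] ruled out size $O(n^{2-\varepsilon})$ for List $H$-Coloring whenever the undirected graph $H$ is not a bi-arc graph. They left the problem without lists open.
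- Berkman and Haviv [BH] proved this bound without lists when $H$ is a non-bipartite *projective core*.
- Chen, Jansen and Pieterse [CJP] determined which *Boolean* languages have a nontrivial compression.
- For larger domains, Lagerkvist and Wahlström [LW] gave sufficient conditions for small kernels. Haviv [Hav] gave lower bounds for languages consisting of disequality and a permutation-invariant relation, and for list variants.
- Dichotomies are known for the combinatorial parameter *non-redundancy*. It is $O(n)$ or $\Theta(n^2)$ for binary languages [BCK], and $O(n^{r-2^{1-r}})$ or $\Theta(n^r)$ in arity $r$ [Car]. These do not classify compression. For example, 2-SAT has quadratic non-redundancy and a constant-size compression.

### New results

Section 2 defines what it means for $\Gamma$ to have a *hard corner of arity $r$*, and shows that this property is decidable.

**Theorem 1.** Let $r\ge2$, and let $\Gamma$ be any constraint language whose relations have arity at most $r$.

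1. If $\Gamma$ has no hard corner of arity $r$, then $\mathrm{CSP}(\Gamma)$ has a compression of size $O(n^{r-2^{1-r}}\log n)$. If $r=2$, it has one of size $O(n\log n)$.
2. Otherwise, $\mathrm{CSP}(\Gamma)$ has no compression of size $O(n^{r-\varepsilon})$ for any $\varepsilon>0$, unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

The case $r=2$ classifies the homomorphism problem for every graph, digraph or edge-colored digraph, with any fixed family of permitted lists. The setting of [CJOPR] is that of one symmetric relation with all lists permitted.

The next theorem answers the question of [CJOPR] and removes the projectivity hypothesis of [BH].

**Theorem 2.** Let $H$ be any loopless non-bipartite graph and let $\varepsilon>0$. Unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$, $H$-Coloring has no oracle protocol of cost $O(n^{2-\varepsilon})$, and hence no compression of that size.

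For all other graphs $H$, the problem is solvable in polynomial time.

The lower bound in [CJOPR] uses OR-cross-composition [BJK14], and lower bounds obtained that way also apply to oracle protocols. Our last result therefore shows that this method cannot prove Theorem 1, unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

**Theorem 3.** There is a binary language on five elements whose CSP has an oracle protocol of cost $O(n\log n)$, but has no compression of size $O(n^{2-\varepsilon})$ for any $\varepsilon>0$ unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

### Sources of ideas

Shrinking domains by solving an auxiliary instance is an idea of Maróti [Mar]. The final sparsification step in Section 3 adapts [BCK, Car]. Section 4 extends the statistical-distance method of Drucker [Dru] by a hybrid argument. Section 5 adapts the minimal-retract arguments of Larose and Zádori [LZ] and of Meyer and Opršal [MO] to Lovász's neighborhood complex.

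### Results used without proof

**Fact A** (CSP dichotomy [Bul, Zhu], in the form given by [KMM]). If a finite structure has a polymorphism $s$ satisfying $s(x,y,z,x)=s(y,x,y,z)$, then its CSP is in P. In that case solutions can also be found in polynomial time [BJK05]. Otherwise its CSP is NP-complete under many-one reductions. We call such an $s$ a *Siggers polymorphism*.

**Fact B** [Erd]. A subset of $[n]^r$ that contains no product of $r$ two-element sets has $O(n^{r-2^{1-r}})$ elements.

**Fact C** ([Dru]; see the noise-sensitivity lemma in [Del]). Let $g$ map $\{0,1\}^T$ to binary strings of length at most $T/8-1$, and let $U$ be uniform on $\{0,1\}^T$. Let $\delta_j$ be the statistical distance between the distributions of $g(U)$ given $U_j=0$ and given $U_j=1$. Then the average of $\delta_j$ over $j\in[T]$ is at most $1/2$.

**Fact D** (see [Del, Section 2]). Fix constants $0\le\alpha<\beta\le1$. Given two circuits that sample distributions, consider the promise problem of accepting when their statistical distance is at least $\beta$ and rejecting when it is at most $\alpha$. This problem is in $\mathsf{NP/poly}$.

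**Fact E** [DM]. Vertex Cover on $n$-vertex graphs has no oracle protocol of cost $O(n^{2-\varepsilon})$ for any $\varepsilon>0$, unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

## 2. The criterion

### 2.1 Normalization

Replacing $\Gamma$ by its core does not change the CSP, so assume that every endomorphism of $\Gamma$ is an automorphism.

We may then add all singleton unary relations, because they can be eliminated using $|D|$ extra variables. Add a variable $v_d$ for each $d\in D$. Impose $R(v_{d_1},\dots,v_{d_k})$ for every original relation $R$ and every $(d_1,\dots,d_k)\in R$. Replace each constraint $x\in\{d\}$ by identifying $x$ with $v_d$. Any solution restricts to an automorphism on the variables $v_d$, and composing with its inverse gives a solution of the instance with constants.

In Sections 2–4, $\Gamma$ denotes this core with singletons. The criterion for an arbitrary language refers to its normalization.

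### 2.2 Typed instances

A *type* is a map $e:D\to D$ with $e\circ e=e$. Write $D_e=e(D)$.

A tuple of types $\bar e=(e_1,\dots,e_k)$ *preserves* $R\in\Gamma$ if $(e_1(d_1),\dots,e_k(d_k))\in R$ for all $d\in R$. In that case we call
$$R_{\bar e}=R\cap(D_{e_1}\times\dots\times D_{e_k})$$
a *typed relation*. We regard $R$ and $\bar e$ as part of its data. There are finitely many typed relations.

A *typed instance* is an instance of $\mathrm{CSP}(\Gamma)$ with a type $e_x$ for each variable $x$, such that the types in each constraint preserve its relation. A *typed solution* is a solution $z$ with $z(x)\in D_{e_x}$ for all $x$. Applying the types to any solution gives a typed solution. So a typed instance is satisfiable exactly when it has a typed solution.

For a typed instance $J$ and a variable $u$, let $\mathrm{Val}(J,u)$ be the set of values of $u$ in typed solutions. A set is *$e$-definable* if it equals $\mathrm{Val}(J,u)$ for some $J$ and some $u$ of type $e$.

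The set $D_e$ is $e$-definable. An intersection of two $e$-definable sets is $e$-definable: take disjoint defining instances and identify their distinguished variables. Hence any $a,b\in D_e$ lie in a smallest $e$-definable set. We denote it by $\langle a,b\rangle$; the type will be clear from context.

### 2.3 Moves

For distinct $b,c\in D_e$, consider the following problem.

> $\mathrm{Move}(e,b,c)$. The input is a typed instance $J$, a typed solution $z_0$, and a variable $u$ of type $e$ with $z_0(u)=b$. Decide whether $c\in\mathrm{Val}(J,u)$.

We encode this as a CSP. The structure $\mathbb A(e,b,c)$ has as its domain all triples $(f,\beta,\gamma)$, where $f$ is a type and $\beta,\gamma\in D_f$. For every typed relation $R_{\bar f}$ and every $\bar\beta\in R_{\bar f}$, it has the relation
$$R_{\bar f,\bar\beta}=\bigl\{((f_j,\beta_j,\gamma_j))_j:\bar\gamma\in R_{\bar f}\bigr\}.$$
It also has the unary relation $U=\{(e,b,c)\}$.

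Call the move $(e,b,c)$ *easy* if $\mathbb A(e,b,c)$ has a Siggers polymorphism, and *hard* otherwise.

**Lemma 4.** If $(e,b,c)$ is easy, then $\mathrm{Move}(e,b,c)$ can be solved in polynomial time, and a witnessing typed solution can be found. If it is hard, the problem is NP-complete. The sets $\langle a,b\rangle$ are computable from $\Gamma$.

*Proof.* Given $(J,z_0,u)$, replace each constraint $R(\bar x)$ with types $\bar f$ by $R_{\bar f,z_0(\bar x)}(\bar x)$, and add $U(u)$. Ignoring unconstrained variables, the solutions of the new instance are exactly the maps $x\mapsto(e_x,z_0(x),z(x))$, where $z$ is a typed solution of $J$ with $z(u)=c$.

Conversely, take an instance of $\mathrm{CSP}(\mathbb A(e,b,c))$. Each occurrence of a variable in a constraint prescribes the first two coordinates of its value. If two prescriptions conflict, output the no-instance consisting of $u$ and the constraint $u\in\{b\}$. Otherwise, delete unconstrained variables and merge all variables constrained by $U$ into one variable $u$, creating such a variable if there is none. The prescriptions give types and a typed solution $z_0$, so we can invert the first translation.

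The two problems are thus equivalent, and Fact A gives the first two claims.

For the last claim, note that $\langle b,b\rangle=\{b\}$. For $a,c\ne b$, we have $c\in\langle a,b\rangle$ exactly when every yes-instance of $\mathrm{Move}(e,b,a)$ is a yes-instance of $\mathrm{Move}(e,b,c)$. The translations above do not depend on the target value. So this holds exactly when $\mathbb A(e,b,a)$ has a homomorphism to $\mathbb A(e,b,c)$, which is decidable. ∎

### 2.4 Corners

Fix a typed relation $R_{\bar e}$ of arity $r\ge 2$. All tuples in this subsection lie in $\prod_iD_{e_i}$. Write $b[i\leftarrow c]$ for the tuple $b$ with its $i$th entry replaced by $c$.

A pair of tuples $(a,b)$ is a *corner* if

- $b\notin R$, and
- for every nonempty $S\subseteq[r]$, the tuple that equals $a$ on $S$ and $b$ elsewhere lies in $R$.

In particular, $a\in R$ and $a_i\ne b_i$ for all $i$. We call $a$ the *apex* of the corner, and define
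$$\mathrm{box}(a,b)=\prod_{i=1}^r\langle a_i,b_i\rangle .$$
If $a',b'\in\mathrm{box}(a,b)$, then $\mathrm{box}(a',b')\subseteq\mathrm{box}(a,b)$. A corner is *minimal* if no corner of the same typed relation has a box strictly contained in its box.

**Definition.** A *hard corner of arity $r$* is a minimal corner $(a,b)$ of an $r$-ary typed relation $R_{\bar e}$ such that all $r$ moves $(e_i,b_i,a_i)$ are hard.

By Lemma 4, the existence of a hard corner is decidable.

**Lemma 5.** Let $(a,b)$ be a corner.

1. Every tuple of $\mathrm{box}(a,b)$ that agrees with $a$ in some coordinate lies in $R$.
2. If $(a,b)$ is minimal and $c\in R\cap\mathrm{box}(a,b)$, then $a_i\in\langle b_i,c_i\rangle$ for some $i$.
3. There is a minimal corner $(a',b')$ such that, for every $i$, we have $a'_i\in\langle a_i,b'_i\rangle$ and $a[i\leftarrow a'_i]\in R$.

*Proof.* (1) Fix $i$. The product with $i$th factor $\{a_i\}$ and other factors $\{a_j,b_j\}$ is contained in $R$.

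If we fix all coordinates except the $j$th using singleton constraints, the values in $D_{e_j}$ that complete a tuple of $R$ form an $e_j$-definable set. If this set contains $a_j$ and $b_j$, it contains $\langle a_j,b_j\rangle$. We can therefore enlarge the factors $\{a_j,b_j\}$ to $\langle a_j,b_j\rangle$ one at a time, and the product stays inside $R$.

(2) Change $b$ into $c$ one coordinate at a time. At some step we have a tuple $d\in\mathrm{box}(a,b)\setminus R$ and an index $i$ with $d_i=b_i$ and $d[i\leftarrow c_i]\in R$.

The pair $(a[i\leftarrow c_i],d)$ is a corner. Indeed, the condition for $S=\{i\}$ holds by the choice of $d$, and the condition for every other nonempty $S$ holds by (1). Its box is contained in $\mathrm{box}(a,b)$, so the two boxes are equal. Comparing their $i$th factors gives the claim.

(3) Among the corners with apex $a$, choose $(a,b^*)$ with an inclusion-minimal box $P$. Let $(a',b')$ be a minimal corner whose box is contained in $P$.

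Since $b'\in P\setminus R$, part (1) shows that $(a,b')$ is a corner. Its box is contained in $P$ and therefore equals $P$. Hence $a'_i\in\langle a_i,b'_i\rangle$ for all $i$. The tuple $a[i\leftarrow a'_i]$ lies in $P$ and agrees with $a$ in some coordinate, because $r\ge2$. By (1), it lies in $R$. ∎

## 3. The upper bound

Assume that $\Gamma$ has no hard corner of arity $r$. The algorithm first shrinks the domains until no typed solution uses an apex, and then discards constraints.

Remove duplicate constraints from the input $I$, and give every variable the identity type. Only the types will change during the first phase. Write $D_x=D_{e_x}$.

### 3.1 Shrinking the domains

Define a typed instance $M(I)$ as follows.

- For every variable $x$ of $I$ and every $d\in D_x$, it has a variable $(x,d)$ of type $e_x$.
- For every constraint $R(x_1,\dots,x_k)$ of $I$, with types $\bar e$, and every $d\in R_{\bar e}$, it has the constraint $R((x_1,d_1),\dots,(x_k,d_k))$.

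A typed solution of $M(I)$ is a family of maps $p_x:D_x\to D_x$ that sends the typed relation of each constraint of $I$ into itself. The identity maps form one typed solution. Every typed solution $z$ of $I$ gives another, consisting of the constant maps $p_x\equiv z(x)$.

**Reduction rule.** Choose

- an $r$-ary constraint $R(x_1,\dots,x_r)$ of $I$, with types $\bar e$;
- a tuple $b\in\prod_jD_{x_j}$ outside $R$;
- an index $i$ and a value $c\in D_{x_i}$ such that $b[i\leftarrow c]\in R$ and the move $(e_i,b_i,c)$ is easy.

Form $M'$ from $M(I)$ by adding a variable $w$ of type $e_i$, the constraint $w\in\{c\}$, and the constraint
$$R\bigl((x_1,b_1),\dots,(x_{i-1},b_{i-1}),\,w,\,(x_{i+1},b_{i+1}),\dots,(x_r,b_r)\bigr).$$
The identity maps, together with $w=c$, form a typed solution of $M'$ in which $u=(x_i,b_i)$ has value $b_i$. Use Lemma 4 to search for a typed solution of $M'$ with $u=c$. If one is found, with maps $(p_x)$, replace every type $e_x$ by the iterate
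$$e'_x=(p_x\circ e_x)^{|D|!}.$$

**Lemma 6.** A successful application of the rule gives a typed instance and strictly decreases $\sum_x|D_x|$.

*Proof.* The $|D|!$-th iterate of any self-map of $D$ is idempotent. The family $(p_x\circ e_x)$ preserves every constraint of $I$, so $(e'_x)$ does too. Also $e'_x(D)\subseteq p_x(D_x)\subseteq D_x$.

The map $p_{x_1}\times\dots\times p_{x_r}$ sends the finite set $R_{\bar e}$ into itself. By the added constraints and the equation $p_{x_i}(b_i)=c$, it also sends $b\notin R_{\bar e}$ into $R_{\bar e}$. So it is not injective. Hence some $p_{x_j}$ is not injective, and $D_{x_j}$ shrinks. ∎

Apply the rule until no choice succeeds. There are at most $|D|n$ rounds, each with polynomially many choices, so this takes polynomial time.

**Lemma 7.** At termination, let $z$ be a typed solution of $I$, and let $R(\bar x)$ be an $r$-ary constraint with types $\bar e$. Then $z(\bar x)$ is not the apex of a corner of $R_{\bar e}$.

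*Proof.* Suppose that $a=z(\bar x)$ is an apex. Take the minimal corner $(a',b')$ from Lemma 5(3). It is not hard, so some move $(e_i,b'_i,a'_i)$ is easy. The constraint $R(\bar x)$, the tuple $b'$, the index $i$ and the value $c=a'_i$ are then a valid choice for the rule.

Consider the resulting instance $M'$ and $u=(x_i,b'_i)$. The identity maps show that $b'_i\in\mathrm{Val}(M',u)$. Since $a[i\leftarrow c]\in R$, the constant maps given by $z$, together with $w=c$, also satisfy $M'$. Hence $a_i\in\mathrm{Val}(M',u)$.

The set $\mathrm{Val}(M',u)$ is $e_i$-definable, so it contains $\langle a_i,b'_i\rangle$, which contains $c$. The rule therefore succeeds, a contradiction. ∎

### 3.2 Discarding constraints

For each $r$-ary typed relation, let $R^\circ_{\bar e}$ be $R_{\bar e}$ with the apexes of all its corners removed. We build an instance $I'$ over a fixed finite language. It contains

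- the constraints $x\in D_x$;
- the $O(n^{r-1})$ constraints of $I$ of arity less than $r$;
- for each $r$-ary typed relation $R_{\bar e}$, the constraints $R^\circ_{\bar e}(\bar x)$ for a selected subset of the scopes $\bar x$ on which $R_{\bar e}$ occurs in $I$.

By Lemma 7, if $I$ is satisfiable then so is $I'$, whichever scopes are selected. We select them, separately for each typed relation, so that every solution $z$ of $I'$ satisfies $I$.

**General $r$.** Process the scopes in any order. Select a scope unless doing so would create a product of $r$ two-element sets among the selected scopes. By Fact B, we select $O(n^{r-2^{1-r}})$ scopes.

An omitted scope $\bar x$ lies in a product $\prod_i\{x_i,x'_i\}$ whose other $2^r-1$ members were selected. If $z(\bar x)\notin R$, then $(z(\bar x'),z(\bar x))$ is a corner of $R_{\bar e}$. This contradicts $z(\bar x')\in R^\circ_{\bar e}$.

**The case $r=2$.** View the scopes as the edges of a bipartite graph between two copies of the variable set. Select a spanning forest, which has fewer than $2n$ edges.

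For $\beta\in D_{e_2}$, put $N(\beta)=\{\alpha:(\alpha,\beta)\in R_{\bar e}\}$. If $(\alpha,\beta)$ and $(\alpha,\beta')$ both lie in $R^\circ_{\bar e}$, then $N(\beta)=N(\beta')$. Indeed, an element $\alpha'\in N(\beta)\setminus N(\beta')$ would make $((\alpha,\beta),(\alpha',\beta'))$ a corner, and the other inclusion is symmetric.

For an omitted scope $(x,y)$, the forest contains a path $x=x_1,y_1,x_2,\dots,x_k,y_k=y$. Therefore
$$z(x)\in N(z(y_1))=\dots=N(z(y_k)),$$
so $z$ satisfies the omitted constraint.

Each constraint of $I'$ takes $O(\log n)$ bits to write. This proves Theorem 1(1). ∎

**Remark.** The output can be made an instance of $\mathrm{CSP}(\Gamma)$ itself, with the same size bound. If $\Gamma$ has a Siggers polymorphism, simply solve the instance. Otherwise $\Gamma$ pp-constructs every finite structure [BOP], so each variable and constraint of $I'$ can be replaced by a constant-size gadget.

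## 4. The lower bound

### 4.1 A covering problem that cannot be compressed

Fix an NP-complete language $L\subseteq\{0,1\}^*$. Let $w=(w_{i,j})_{i\in[r],\,j\in[t]}$ be an array of strings of length $s$, and let $G\subseteq[t]^r$. We say that $w$ *covers* $G$ if every $h\in G$ has a coordinate $i$ with $w_{i,h_i}\in L$.

**Lemma 8.** Suppose a polynomial-time algorithm maps each pair $(w,G)$ to an instance of a fixed CSP that has at most $t\cdot\mathrm{poly}(s)$ variables and is satisfiable exactly when $w$ covers $G$. If this CSP has a compression of size $O(n^{r-\varepsilon})$ for some $\varepsilon>0$, then $\mathsf{NP}\subseteq\mathsf{coNP/poly}$.

*Proof.* We may assume $\varepsilon<1$. Let $F(w,G)$ be the result of running the algorithm and then the compression. Choose $t$ to be a sufficiently high fixed power of $s$. Then $|F(w,G)|\le t^r/8-1$ for all large $s$.

We show that the complement of $L$ is in $\mathsf{NP/poly}$. Fix a large $s$, and let $Y$ and $N$ be the sets of strings of length $s$ inside and outside $L$. If either is empty, the advice can say so. Assume both are nonempty.

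For $h\in[t]^r$ and a uniformly random $G\subseteq[t]^r$, let $\delta(w,h)$ be the statistical distance between the distributions of $F(w,G)$ given $h\in G$ and given $h\notin G$. We use two observations.

- (a) For every $w$, the average of $\delta(w,h)$ over $h$ is at most $1/2$. This is Fact C.
- (b) Suppose $w_{i,h_i}\in N$ for all $i$, and all other entries of $w$ lie in $Y$. Then $w$ covers $G$ exactly when $h\notin G$. The two distributions have disjoint supports, so $\delta(w,h)=1$.

A *test* $\tau$ consists of a tuple $h$, an index $i$, and all entries of $w$ except $w_{i,h_i}$. For a string $v$ of length $s$, let $\delta_\tau(v)$ be the value of $\delta(w,h)$ when the missing entry is $v$. Put $\gamma=1/(2r)$.

**Claim.** For all distributions $\nu$ on $N$ and $\mu$ on $Y$, some test $\tau$ satisfies
$$\mathbb E_{v\sim\nu}\,\delta_\tau(v)-\mathbb E_{y\sim\mu}\,\delta_\tau(y)\ge\gamma .$$

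To prove the claim, define an experiment for each $0\le k\le r$. Choose $h$ uniformly. Draw the entries $w_{i,h_i}$ with $i\le k$ from $\nu$, and all other entries from $\mu$, independently. Let $\lambda_k$ be the expectation of $\delta(w,h)$.

For $k=0$, the array $w$ is independent of $h$, so $\lambda_0\le1/2$ by (a). By (b), $\lambda_r=1$. Hence $\lambda_k-\lambda_{k-1}\ge\gamma$ for some $k$. These two experiments differ only in the distribution of $w_{k,h_k}$. By averaging, we can fix $h$ and all other entries while keeping the gap. This proves the claim.

Now apply the minimax theorem to the finite game in which one player picks a test $\tau$, the other picks $(v,y)\in N\times Y$, and the payoff is $\delta_\tau(v)-\delta_\tau(y)$. By the claim, there is a distribution on tests whose expected payoff is at least $\gamma$ for every pair $(v,y)$.

Sample tests $\tau_1,\dots,\tau_m$ from this distribution, where $m=O(s)$ is a sufficiently large power of two, and put
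$$d(v)=\frac1m\sum_{\ell=1}^m\delta_{\tau_\ell}(v).$$
By Hoeffding's inequality and a union bound, some sample makes $d(v)$ lie within $\gamma/4$ of its expectation for all $2^s$ strings $v$. For this sample, $\min_N d-\max_Y d\ge\gamma/2$. So there is an integer multiple $\alpha$ of $\gamma/4$ with
$$d\le\alpha\ \text{ on }Y,\qquad d\ge\alpha+\gamma/4\ \text{ on }N.$$

Take the tests and $\alpha$ as advice. Given $v$, build two sampling circuits. Each picks $\ell\in[m]$ uniformly, inserts $v$ into $\tau_\ell$ to obtain $w$ and $h$, and outputs $(\ell,F(w,G))$. The first draws $G$ conditioned on $h\in G$, and the second draws it conditioned on $h\notin G$.

The circuits have polynomial size, and their statistical distance is exactly $d(v)$. There are only constantly many possible values of $\alpha$. Fact D therefore puts the complement of $L$ in $\mathsf{NP/poly}$. ∎

### 4.2 Proof of Theorem 1(2)

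Let $(a,b)$ be a hard corner of the $r$-ary typed relation $R_{\bar e}$. By Lemma 4, $L$ reduces to each problem $\mathrm{Move}(e_i,b_i,a_i)$.

Given $(w,G)$, apply the $i$th reduction to each string $w_{i,j}$. At the distinguished variable $u_{i,j}$ of the result, attach a fixed typed instance defining $\langle a_i,b_i\rangle$. We obtain a typed instance $J_{i,j}$ of size $\mathrm{poly}(s)$. The $e_i$-definable set $X_{i,j}=\mathrm{Val}(J_{i,j},u_{i,j})$ satisfies
$$b_i\in X_{i,j}\subseteq\langle a_i,b_i\rangle,\qquad a_i\in X_{i,j}\iff w_{i,j}\in L .$$

Take the disjoint union of all the $J_{i,j}$, and add the constraint $R(u_{1,h_1},\dots,u_{r,h_r})$ for every $h\in G$. The result is a typed instance with at most $t\cdot\mathrm{poly}(s)$ variables.

Suppose that $w$ covers $G$. Set $u_{i,j}=a_i$ if $w_{i,j}\in L$, and $u_{i,j}=b_i$ otherwise, and extend this assignment to each $J_{i,j}$. The added constraints hold by the definition of a corner.

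Conversely, suppose the instance is satisfiable, and take a typed solution. For $h\in G$, the tuple $c$ of values on the corresponding constraint lies in $R\cap\mathrm{box}(a,b)$. By Lemma 5(2), some $i$ satisfies
$$a_i\in\langle b_i,c_i\rangle\subseteq X_{i,h_i}.$$
Thus $w_{i,h_i}\in L$, and $w$ covers $G$.

Forget the types and apply Lemma 8. ∎

## 5. H-Coloring without lists

The graph $H$ need not be projective. We show that its bipartite double cover nevertheless has a projective retract, and that this suffices.

### 5.1 A projective retract

A *bigraph* $B=(X,Y,E)$ is a finite bipartite graph with named sides. Homomorphisms of bigraphs preserve the sides. A *retract* is the subgraph induced by the image of an endomorphism $g$ with $g\circ g=g$.

The power $B^k$ has sides $X^k$ and $Y^k$, with coordinatewise adjacency. Call $B$ *projective* if, for every $k$, every homomorphism $f:B^k\to B$ with $f(v,\dots,v)=v$ for all $v$ is the projection onto one coordinate, the same on both sides.

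The *double cover* $H^*$ has two copies of $V(H)$ as its sides. A vertex $x$ on the first side is adjacent to $y$ on the second exactly when $xy\in E(H)$.

**Lemma 9.** If $H$ is loopless and non-bipartite, then $H^*$ has a projective retract that contains an induced path on four vertices.

*Proof.* Let $H_0$ be a non-bipartite component of $H$. Then $H_0^*$ is connected. It is a retract of $H^*$, since all other components can be mapped to one of its edges. So we may assume that $H$ is connected.

For a connected bigraph $B=(X,Y,E)$ with an edge, let $K(B)$ be the simplicial complex whose faces are the nonempty subsets of $X$ that have a common neighbor. This complex is connected. Homomorphisms of bigraphs induce simplicial maps, compatibly with composition. All homology below has rational coefficients.

**Step 1: $K(H^*)$ has nonzero homology in some positive degree.** Consider
$$\sum_{(S,T)}(-1)^{|S|+|T|},$$
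where the sum ranges over pairs of nonempty sets $S,T\subseteq V(H)$ such that every vertex of $S$ is adjacent to every vertex of $T$.

For a fixed face $S$, the sum over $T$ equals $(-1)^{|S|-1}$. So the total is the Euler characteristic of $K(H^*)$. Swapping $S$ and $T$ preserves the summand, and it fixes no pair because $H$ is loopless. The Euler characteristic is therefore even. A connected complex with no homology in positive degrees has Euler characteristic $1$, so the claim follows.

Choose a retract $B=(X,Y,E)$ of $H^*$ with as few vertices as possible such that $K=K(B)$ has nonzero homology in some positive degree. Like every retract of $H^*$, it is connected and has an edge. Let $q$ be the least positive degree in which the homology of $K$ is nonzero, and let $W$ be that homology group.

**Step 2: every non-bijective endomorphism $g$ of $B$ acts nilpotently on $W$.** Some iterate of $g$ is a retraction onto a proper retract $B'$ of $B$. Its action on $W$ factors through the degree-$q$ homology of $K(B')$. This is zero by the minimality of $B$.

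**Step 3: distinct vertices $v,v'$ on the same side never satisfy $N(v)\subseteq N(v')$.** Otherwise, the map $g$ that sends $v$ to $v'$ and fixes all other vertices is a non-bijective endomorphism. For every face $\sigma$, the set $\sigma\cup g(\sigma)$ is a face. So $g$ induces a map homotopic to the identity on $K$. Since $W\neq0$, this contradicts Step 2.

Now let $f:B^k\to B$ satisfy $f(v,\dots,v)=v$ for all $v$. We may assume $k\ge2$. Fix an edge $x_0y_0$, and define endomorphisms $f_1,\dots,f_k$ of $B$ by
$$f_i(x)=f(x_0,\dots,x,\dots,x_0),\qquad f_i(y)=f(y_0,\dots,y,\dots,y_0),$$
where the argument is placed in position $i$.

**Step 4: some $f_i$ is an automorphism.** View the points of the geometric realization $|K|$ as probability distributions supported on faces. Let $\Phi(p_1,\dots,p_k)$ be the distribution of $f(x_1,\dots,x_k)$ when the $x_i\sim p_i$ are independent.

If each $p_i$ is supported in $N(y_i)$, then this distribution is supported in $N(f(y_1,\dots,y_k))$. So $\Phi$ is a continuous map $|K|^k\to|K|$.

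Let $\Delta:|K|\to|K|^k$ be the diagonal map. If $p$ is supported in $N(y)$, then so is $\Phi(p,\dots,p)$. Hence $\Phi\circ\Delta$ is homotopic to the identity along straight lines.

Let $\iota_i:|K|\to|K|^k$ be the inclusion of the $i$th factor, with all other coordinates equal to $x_0$. Then $\Phi\circ\iota_i$ is the map induced by $f_i$.

The complex $K$ is connected and has no homology in degrees $1,\dots,q-1$. By the Künneth formula, the coordinate projections identify the degree-$q$ homology of $|K|^k$ with $W^k$. Therefore $\Delta_*=\sum_i(\iota_i)_*$ in degree $q$. Applying $\Phi_*$ gives
$$\mathrm{id}_W=\sum_{i=1}^k(f_i)_* .$$
The left side has nonzero trace, so some $(f_i)_*$ is not nilpotent. By Step 2, this $f_i$ is bijective, and hence an automorphism. Say $i=1$.

**Step 5: $f$ is the first projection.** Each edge $\eta=(\bar x,\bar y)$ of $B^{k-1}$ defines an endomorphism $g_\eta$ of $B$ by $x\mapsto f(x,\bar x)$ and $y\mapsto f(y,\bar y)$. By Step 4, at least one $g_\eta$ is an automorphism.

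Suppose that $g_\eta$ is an automorphism and that $\eta'$ shares an endpoint with $\eta$. Then $g=g_\eta^{-1}\circ g_{\eta'}$ fixes one side of $B$ pointwise. Every $v$ on the other side therefore satisfies $N(v)\subseteq N(g(v))$, and Step 3 gives $g(v)=v$. Thus $g_{\eta'}=g_\eta$.

The bigraph $B^{k-1}$ is connected. Indeed, it has no isolated vertices, and any two vertices on the same side of $B$ are joined by walks of every sufficiently large even length. So all the maps $g_\eta$ coincide, and $f$ depends only on its first argument. Since $f(v,\dots,v)=v$, it is the first projection. This proves that $B$ is projective.

Finally, $B$ is not complete bipartite, since otherwise $K$ would be a simplex. Take a shortest path between two nonadjacent vertices on opposite sides. Its first four vertices induce a path. ∎

### 5.2 Proof of Theorem 2

We may assume that $H$ is a core. Let $B=(X,Y,E)$ be the retract from Lemma 9. Write its induced path as $b_1,a_2,a_1,b_2$, with $a_1,b_1\in X$ and $a_2,b_2\in Y$. Read $a_1,a_2$ as *true* and $b_1,b_2$ as *false*. The only non-edge between $\{a_1,b_1\}$ and $\{a_2,b_2\}$ is $b_1b_2$, so a single edge expresses a Boolean OR.

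**Gadgets.** Let $S=\{s^1,\dots,s^k\}$ be a nonempty relation in which each coordinate ranges over one side of $B$. Take a copy of $B^k$ and precolor each diagonal vertex $(v,\dots,v)$ with $v$. Let the $j$th terminal be the vertex $(s^1_j,\dots,s^k_j)$.

The homomorphisms to $B$ that extend this precoloring are exactly the $k$ projections. So the terminals can take exactly the tuples of $S$. This gives constant-size gadgets for

- the *link* relation $\{(a_1,a_2),(b_1,b_2)\}$;
- the ternary relation on $\{a_1,b_1\}$ describing the inputs and output of a NAND gate.

**Reduction.** Let $(G,\kappa)$ be an $n$-vertex instance of Vertex Cover. Build a precolored bigraph $G'$ as follows.

1. For each $v\in V(G)$, create $x_v$ on the first side and $y_v$ on the second, and join them by a link gadget.
2. For each edge $vw$ of $G$, add the edge $x_vy_w$.
3. Take a standard counting circuit with $O(n)$ NAND gates that tests whether at most $\kappa$ of its inputs $x_v$ are true. Implement its gates by gadgets, and precolor its output with $a_1$.

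The bigraph $G'$ has $O(n)$ vertices. Its precoloring extends to a homomorphism to $B$ exactly when $G$ has a vertex cover of size at most $\kappa$.

Since $B$ is a retract of $H^*$, the precoloring extends to a homomorphism to $B$ exactly when it extends to one to $H^*$. Side-preserving homomorphisms $G'\to H^*$ are the same as ordinary graph homomorphisms $G'\to H$.

It remains to remove the precoloring. Add a copy of $H$, and identify each precolored vertex with its color in that copy. Any homomorphism from the resulting graph to $H$ restricts to an automorphism on the copy, because $H$ is a core. Composing with the inverse automorphism restores the precoloring, so the answer is unchanged. If the identifications create a loop, the answer is no, and we output the complete graph on $|V(H)|+1$ vertices instead.

We have reduced Vertex Cover on $n$ vertices to $H$-Coloring on $O(n)$ vertices. Fact E completes the proof. ∎

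## 6. Proof of Theorem 3

Let $D=\{0,1,2,3,*\}$. The language consists of the relation $Q=D^2\setminus\{(*,*)\}$ and, for $j=1,2,3$, the relations
$$P_j=\{(j,1)\}\cup\{(k,0):k\in\{1,2,3\}\setminus\{j\}\}\cup\{(*,*)\}.$$
Consider the graph formed on the variables by the $P$-constraints. On each connected component, a solution of these constraints either uses only $*$ or avoids $*$. The all-$*$ assignment always satisfies them.

**The protocol.** For each $j$, view the $P_j$-constraints as a bipartite graph between two copies of the variable set, and send a spanning forest to the oracle. This costs $O(n\log n)$ bits. Since $P_j$ is the graph of a partial function, the forest constraints imply all the $P_j$-constraints.

The oracle returns the set $Z$ of variables whose component has a $*$-free solution of its $P$-constraints. These solutions can be chosen independently on different components. So the instance is satisfiable exactly when every $Q$-constraint contains a variable of $Z$. The player checks this without further communication.

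**The lower bound.** Reduce $L$ to positive 1-in-3-SAT. Add a new variable $u$. For each old variable $x$, add the clauses $(x,p_x,q_x)$ and $(u,p_x,q'_x)$, where $p_x,q_x,q'_x$ are new. The formula becomes connected. Its satisfiability is unchanged, since we can set $p_x=0$, $q_x=1-x$ and $q'_x=1-u$.

Replace each clause $(x_1,x_2,x_3)$ by a new variable $c$ and the three constraints $P_j(c,x_j)$. The resulting instance always has the all-$*$ solution. It has a solution with $u\ne*$ exactly when the original string lies in $L$.

Given $(w,G)$ with $r=2$, build these instances disjointly for all strings $w_{i,j}$, with distinguished variables $u_{i,j}$. Add $Q(u_{1,h_1},u_{2,h_2})$ for each $h\in G$. The result has at most $t\cdot\mathrm{poly}(s)$ variables and is satisfiable exactly when $w$ covers $G$. Lemma 8 applies. ∎
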